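# Stable finite-time singularities of the Willmore flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Willmore flow of closed surfaces in $\mathbb R^3$ can become singular in finite time. In every genus this happens for an open set of embedded surfaces with energy below $8\pi+\delta$, and a catenoidal neck pinches off. The bound $8\pi$ is sharp for spheres. Open sets of such initial data are $C^0$-dense in every regular homotopy class. We also obtain finite-time singularities under Dirichlet boundary conditions, just above the sharp threshold $4\pi$.

## 1. Introduction

For a surface immersed in $\mathbb R^3$, let $\nu$ be the unit normal, $A$ the second fundamental form, $A^\circ$ its trace-free part, and $\Delta_gF=H\nu$. Put
$$\mathcal W=\tfrac14\int H^2\,d\mu,\qquad W=\Delta_gH+|A^\circ|^2H .$$
The Willmore flow is $\partial_tF=-W\nu$. It satisfies
$$\partial_t(H^2d\mu)=\big(-2W^2+2\operatorname{div}(W\nabla H-H\nabla W)\big)\,d\mu. \tag{1.1}$$

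### Previous results

Kuwert and Schätzle [KS1, KS2, KS3] proved that spheres with $\mathcal W\le8\pi$ flow for all time and converge to round spheres. Tori of revolution with $\mathcal W\le 8\pi$ also flow for all time [DMSS].

Mayer and Simonett [MS1] gave numerical evidence for finite-time singularities. Blatt [B1] proved that certain self-intersecting spheres of revolution become singular in finite *or infinite* time. Mäder-Baumdicker and Seidel [MBS] extended this to a class of self-intersecting spheres without symmetry. These arguments are topological and do not bound the time. Whether a singularity can occur in finite time has remained open; see [MBS, §1.4]. Finite-time singularities are known for other equations, namely penalised Willmore flows [MW, B2] and surface diffusion [Wh].

With clamped boundary, Grunau and Okabe [GO] solve an obstacle problem for surfaces of revolution below the energy $4\pi$. They ask whether such bounds are necessary, and propose studying gradient flows. For their boundary data, without obstacle, Schlierf [Sc] proved global existence when $\mathcal W\le4\pi$. Blatt and Schlierf [BS] treat the Dirichlet problem without symmetry.

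### New results

We say that a flow **pinches** if:

- its maximal existence time $T$ is finite, and $\max|A|\to\infty$ as $t\to T$;
- for some $t_k\to T$ and $\lambda_k\to0$, annular pieces of $F(t_k)/\lambda_k$ converge in $C^2_{\rm loc}$ to a complete catenoid, after rigid motions and reparametrisation.

**Theorem 1.** For every $g\ge0$ and $\delta>0$ there is a nonempty $C^\infty$-open set of embeddings of the closed orientable surface of genus $g$, with $\mathcal W<8\pi+\delta$, whose Willmore flows pinch. For $g=0,1$ it contains surfaces of revolution.

Thus $8\pi$ is the exact threshold for global existence, both for spheres and for tori of revolution.

Theorem 1 also proves the conjecture of [MBS, §1.4] that "avoidable" singularities occur with $\mathcal W\le12\pi$. Indeed, it is shown there that in this energy range an embedded sphere cannot produce an unavoidable singularity.

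**Theorem 2.** Let $F_0:\Sigma\to\mathbb R^3$ be any immersion of a closed surface, and let $\delta>0$. There is a nonempty $C^\infty$-open set of immersions $F$, regularly homotopic to $F_0$, such that $\|F-F_0\|_{C^0}<\delta$, $\mathcal W(F)<\mathcal W(F_0)+4\pi+\delta$, and the flow of $F$ pinches before time $\delta$.

**Theorem 3.** Take the boundary data of [GO]: coaxial circles of radius $\alpha>0$ at heights $\pm1$, with outer conormals $\pm e_3$. There is a smooth embedded annulus of revolution with these data whose clamped Willmore flow has finite maximal existence time. For $\alpha=1$ its energy can be taken below $4\pi+\delta$, for any $\delta>0$.

By [Sc], the constant $4\pi$ is sharp. The underlying configuration is the degenerate one in [GO, Remark 3.3]: two hemispheres joined by a tiny catenoid. We do not determine the blow-up rate.

### Idea of the proof

Join two almost flat sheets by a tiny catenoid at a point $p(t)$. Let $\varepsilon w$ be the signed gap between the sheets. While the flow is smooth, the neck forces $w(p(t),t)\ge0$ in the limit $\varepsilon\to0$ (Section 3). It therefore acts as a point obstacle.

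However, the neck cannot push the sheets apart. The limit equation is $w_t+\Delta^2w=-m\delta_p$ with $m\ge0$ (Section 4). Since the biharmonic heat equation does not preserve positivity, suitable data make these two facts incompatible (Section 5).

Loss of positivity was used in [MS2] to create self-intersections. The difficulty without symmetry is a slow tilting of the sheets along the neck, as in [LR]. We control it using the dilation Jacobi field, in the spirit of the Pohozaev arguments for harmonic maps [LW].

### Quoted results

The *curvature in a ball* $B$ means $\int_{f^{-1}(B)}|A|^2d\mu$, and $\|\cdot\|_2$ is the norm of $L^2(\mu)$. There is a universal $\eta_0>0$ such that the following hold.

- **(A)** [KS2, Theorem 1.2] If a closed flow has curvature at most $\eta_0$ in all balls of radius $r$ at time $t$, then $T-t\ge cr^4$.
- **(B)** [KS2, Proposition 4.6] Suppose the curvature in $B_r(y)$ is at most $\eta_0$ during $[0,t_1]$, where $t_1\le1$. Then $|\nabla^mA|\le C$ over $B_{r/2}(y)$ during that time. Here $C$ depends only on $m$, $r$ and the initial $L^2$ norms of $A,\dots,\nabla^{m+2}A$ over $B_r(y)$. The estimate is local, so a boundary outside the ball is allowed.
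- **(C)** [KS1, Theorem 2.10] If a proper immersion has curvature at most $\eta_0$ in $B_r(y)$, then $|A|^2\le C(\|W\|_2+r^{-2})$ over $B_{r/2}(y)$.
- **(D)** [MŠ; He, Chapter 5] Suppose a conformal immersion of a disc has metric $e^{2\omega}|d\zeta|^2$ and $\int|A|^2d\mu\le\eta_0$. Then $\omega$ differs from a harmonic function by at most a universal constant.
- **(E)** [Si, (1.3)] For a proper immersion and $r\le R$,
$$r^{-2}\mu(f^{-1}B_r(y))\le C\big(R^{-2}\mu(f^{-1}B_R(y))+\|H\|_2^2\big).$$

We also use short-time existence, uniqueness and continuous dependence on smooth initial data.

## 2. Almost minimal necks

Write points of $\mathbb R^3$ as $(x,z)\in\mathbb R^2\times\mathbb R$. A **neck** is a smooth proper immersion $f$ of an open annulus such that:

- each end is mapped diffeomorphically onto the exterior of a disc in $\{z=0\}$;
- $\nu=e_3$ on one end, and $\nu=-e_3$ on the other.

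Gauss–Bonnet gives
$$\|A\|_2^2=8\pi+\|H\|_2^2. \tag{2.1}$$

Parametrise $f$ conformally over $\mathcal C=\mathbb R\times\mathbb R/2\pi\mathbb Z$, with coordinate $\zeta=s+i\theta$. Write the metric as $e^{2\omega}|d\zeta|^2$. Arrange that $\nu=e^{-2\omega}f_s\times f_\theta$ equals $\pm e_3$ near $s=\pm\infty$. This fixes $\zeta$ up to translation.

Let $I_s=[s-1,s+1]\times S^1$. Norms and derivatives on $\mathcal C$ use the flat metric. We write $\langle\cdot\rangle$ for the mean over $\theta$.

We use the spinor representation [KuS, Ta]. There is a nowhere vanishing $\psi=(\psi_1,\psi_2)$, unique up to sign, with
$$f_s-if_\theta=\Phi(\psi):=\Big(\tfrac12(\psi_1^2-\psi_2^2),\,-\tfrac i2(\psi_1^2+\psi_2^2),\,\psi_1\psi_2\Big).$$
Put $D=\partial_s+i\partial_\theta$ and $J\psi=(-\bar\psi_2,\bar\psi_1)$. Then
$$D\psi=UJ\psi,\qquad U=\tfrac12e^\omega H,\qquad e^\omega=\tfrac12|\psi|^2,$$
$$\nu=n(\psi):=|\psi|^{-2}\big(-2\psi_1\bar\psi_2,\ |\psi_1|^2-|\psi_2|^2\big)\in\mathbb C\times\mathbb R,$$
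$$V:=e^{2\omega}|A^\circ|^2=\frac{8|q|^2}{|\psi|^4},\qquad q=\psi_1\partial_\zeta\psi_2-\psi_2\partial_\zeta\psi_1. \tag{2.2}$$
Rotations act on $\psi$ through $SU(2)$ and commute with $J$. For the catenoid,
$$f_c=(\cosh s\cos\theta,\cosh s\sin\theta,s),\quad \psi_c=(e^{\zeta/2},e^{-\zeta/2}),\quad q_c=-1,\quad V_c=2\operatorname{sech}^2s .$$

Near $s=+\infty$ a neck has $\psi_2=0$ and $\psi_1^2\sim ce^\zeta$, with $c\ne0$. Near $s=-\infty$ it has $\psi_1=0$ and $\psi_2^2\sim c'e^{-\zeta}$, with $c'\ne0$. Thus $\psi$ is antiperiodic in $\theta$, and its Fourier modes lie in $\frac12+\mathbb Z$.

Let $a(s),b(s)\in\mathbb C^2$ be the coefficients of $e^{i\theta/2}$ and $e^{-i\theta/2}$. Put
$$\varrho=\tfrac12(|a|^2+|b|^2),\qquad \psi^{s_*}=a(s_*)e^{(\zeta-s_*)/2}+b(s_*)e^{-(\zeta-s_*)/2}.$$
If $\|D\psi\|_{L^{4/3}(I_s)}\le d(s)$ for all $s$, then
$$\|\psi-\psi^{s_*}\|_{L^4(I_s)}\le C\sum_{k\in\mathbb Z}e^{-3|k|/2}d(s+k)+C{\sum_k}'e^{|k|/2}d(s+k). \tag{2.3}$$
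The second sum runs over the integers $k$ for which $s+k$ lies between $s_*$ and $s$, endpoints included.

To prove (2.3), note that $D$ acts on mode $k$ as $\partial_s-k$. Integrating the modes $\pm\frac12$ from $s_*$ gives the second sum. For the other modes, recall that $D\psi$ has compact support and $\psi=O(e^{|s|/2})$. They are therefore obtained by convolving $D\psi$ with the kernel
$$-\frac{e^{3\zeta/2}}{2\pi(1-e^\zeta)}\quad(s<0),\qquad \frac{e^{-3\zeta/2}}{2\pi(1-e^{-\zeta})}\quad(s>0).$$
This is $O(|\zeta|^{-1})$ near $0$ and $O(e^{-3|s|/2})$ elsewhere. The Hardy–Littlewood–Sobolev inequality gives the first sum.

A **centre** is a value of $s$ where $|a|=|b|$. One exists, by the behaviour at the ends. We translate it to $s=0$ and define the **size** and **position** of the neck by
$$\lambda=\varrho(0),\qquad P=\langle f\rangle(0),\qquad p=\langle x\rangle(0).$$
To **normalise** a neck is to rotate it so that $a(0)=(\sqrt\lambda,0)$.

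**Lemma 2.1.** Let $\|H\|_2\le\varepsilon$, with $\varepsilon$ small. Then:

(a) $\|\psi-\psi^{s_*}\|_{L^4(I_s)}\le C\varepsilon\varrho(s_*)^{1/2}e^{|s-s_*|}$ for all $s,s_*$.

(b) For $s\ge0$ we have $|b|\le(e^{-s}+C\varepsilon)|a|$. The direction $a/|a|$ changes by at most $C\varepsilon(1+s)$ on $[0,s]$. The symmetric statements hold for $s\le0$.

(c) If $s$ lies between $0$ and $s'$, then
$$C^{-1}e^{(1-C\varepsilon)|s'-s|}\le\varrho(s')/\varrho(s)\le Ce^{(1+C\varepsilon)|s'-s|}.$$

(d) For one choice of sign, $b(0)=\pm Ja(0)+O(\|\psi-\psi^0\|_{L^4(I_0)})$.

*Proof.* The number $N=\sup_se^{-|s-s_*|}\|\psi\|_{L^4(I_s)}$ is finite. Since $\|U\|_{L^2(\mathcal C)}\le\varepsilon$, we may take $d(s)=\varepsilon Ne^{|s-s_*|}$ in (2.3). The right side is then at most $C\varepsilon Ne^{|s-s_*|}$. Hence $N\le C\varrho(s_*)^{1/2}+C\varepsilon N$, which proves (a) and $\varrho>0$.

The equations for the modes $\pm\frac12$ now give, for $|t|\le1$,
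$$|a(s+t)-e^{t/2}a(s)|+|b(s+t)-e^{-t/2}b(s)|\le C\varepsilon\varrho(s)^{1/2}. \tag{2.4}$$
So the ratios $r_n=|b(n)|/|a(n)|$ satisfy $r_0=1$ and, inductively, $r_{n+1}\le e^{-1}r_n+C\varepsilon$. This gives the first part of (b). For $s\ge0$ the right side of (2.4) is therefore at most $C\varepsilon|a(s)|$. Iteration gives the rest of (b), and (c).

For (d), normalise. The function $\operatorname{Im}\Phi(\psi)=-f_\theta$ has mean zero, while $\langle\Phi(\psi^0)\rangle=\sqrt\lambda\,(b_1,-ib_1,b_2)(0)$. Thus $|b_1(0)|+|\operatorname{Im}b_2(0)|\le C\|\psi-\psi^0\|_{L^4(I_0)}$. Since $|b(0)|=\sqrt\lambda$, (d) follows. ∎

We call the neck **positive** if the sign in (d) is $+$. By (b), any two centres differ by $O(\varepsilon)$. Changing the centre therefore preserves the sign and changes $P$ by $O(\lambda)$.

Now consider a smooth family of necks with small $\|H\|_2$ and fixed ends. The conformal parametrisations can be chosen continuous in $C^\infty_{\rm loc}$, by [AB] and elliptic regularity. Also $|a|-|b|$ changes sign between $s=-1$ and $s=1$. Consequently:

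$(*)$ *Along such a family the sign is constant, and $\limsup_{t'\to t}|p(t')-p(t)|\le C\lambda(t)$.*

**Lemma 2.2.** Let $f_j$ be positive necks with $\|H_j\|_2\to0$.

(a) After normalisation, $(f_j-P_j)/\lambda_j\to f_c$ in $W^{2,2}_{\rm loc}$, and $\nabla\nu_j\to\nabla\nu_c$ in $L^2(\mathcal C)$.

(b) If $s_j\to\pm\infty$, then, after rotations,
$$\big(f_j(\cdot+s_j)-P_j\big)/\varrho_j(s_j)\to e^{\pm s}(\cos\theta,\sin\theta,0)\quad\text{in }W^{2,2}_{\rm loc}.$$
The limit normal is the limit of $n(a_j(s_j))$, or of $n(b_j(s_j))$, respectively.

Moreover, for universal $c,C>0$, every positive neck with $\|H\|_2$ small satisfies the following.

(c) $e^\omega$ and $|f-P|$ both lie between $c\varrho(s)$ and $C\varrho(s)$.

(d) The curvature outside $B_{C\lambda}(P)$ is at most $\eta_0/2$. So is the curvature in any $B_r(y)$ with $r\le c(\lambda+|y-P|)$.

*Proof.* By Lemma 2.1, the rescaled spinors converge in $L^4_{\rm loc}$ to those of the stated limits. So the differentials converge in $L^2_{\rm loc}$. In (a), $\nu_j\to\nu_c$ locally in measure, and $\int|\nabla\nu_j|^2\to8\pi=\int|\nabla\nu_c|^2$ by (2.1). Hence $\nabla\nu_j\to\nabla\nu_c$ strongly.

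Thus (D) applies on all discs in $\mathcal C$ of a fixed small radius. The rescaled $e^{\omega_j}$ converge in $L^2_{\rm loc}$ to positive functions. The harmonic parts in (D) are then locally bounded above by the mean value inequality, and below by Harnack's inequality. As the sequences were arbitrary, $e^\omega\asymp\varrho$.

Integration gives $|f-P|\le C\varrho$. This forces the additive constant in the limit (b) to vanish. The equation $\Delta f=e^{2\omega}H\nu$ upgrades the convergence to $W^{2,2}_{\rm loc}$. In particular it is locally uniform, which gives $|f-P|\ge c\varrho$.

Finally, by (a), the region $\{|s|>S\}$ carries curvature at most $\eta_0/4$ for a fixed large $S$. The remaining piece lies in $B_{C\lambda}(P)$. After rescaling it converges uniformly to a piece of the catenoid, with $L^1$ convergence of the curvature density. A ball as in (d) that meets this piece has radius $O(c\lambda)$. Taking $c$ small proves (d). ∎

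When $\lambda<1$, put $L=\log(1/\lambda)$ and choose $L_\pm>0$ with $\varrho(\pm L_\pm)=1$. By Lemma 2.1(c), $L_\pm/L\to1$ as $\varepsilon,\lambda\to0$.

## 3. The gap at the neck is nonnegative

Define the signed gap of a neck as the following distribution on $\mathbb R^2$:
$$G[f](\phi)=\int z\,\nu_3\,\phi(x)\,d\mu .$$
If $\|H\|_2$ is small, (E) shows that a ball of radius $r$ centred on the neck contains area at least $cr^2$. Applying this where $|z|$ is maximal gives
$$\|z\|_\infty^2\le C\|z\|_2. \tag{3.1}$$

**Proposition 3.1.** Let $f_j$ be positive necks with $\|H_j\|_2+\|z_j\|_2\le K\varepsilon_j$, where $\varepsilon_j\to0$. Then $\lambda_j\le CK\varepsilon_j$.

If $p_j\to p$, then along a subsequence $G[f_j]/\varepsilon_j\to w$ as distributions, where $\|w\|_{W^{2,2}(\mathbb R^2)}\le CK$, and
$$w(p)=\lim_j\frac{2\lambda_j\log(1/\lambda_j)}{\varepsilon_j}\ \ge0. \tag{3.2}$$

*Proof.* We drop the index $j$. Since $\Delta_gz=H\nu_3$, we have $\int|\nabla z|^2\le K^2\varepsilon^2$. No coordinate function is constant on a catenoid, so Lemma 2.2(a) gives $\int|\nabla z|^2\ge c\lambda^2$. Thus $\lambda\le CK\varepsilon$.

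*The two sheets.* By (3.1), every limit plane in Lemma 2.2(b) with $s_j\ge L_+$ is horizontal before rotation. Hence $n(a(s))$ is uniformly close to $\{\pm e_3\}$ for $s\ge L_+$. It is continuous and equals $e_3$ for large $s$. Therefore
$$n(a(L_+))\to e_3,\qquad\text{and likewise}\qquad n(b(-L_-))\to-e_3. \tag{3.3}$$
So $f(\cdot\pm L_\pm)$ subconverge to polar parametrisations of $\mathbb R^2\setminus\{p\}$, with normals $\pm e_3$. We use these to regard limits as functions on the plane.

The region $-L_-+k\le s\le L_+-k$ has area $O(e^{-k})$. The region where $\varrho$ is large is far from $p$. Suppose that functions $Y_j$ are bounded in $L^2(\mu_j)$ over bounded sets and have weak limits $Y_\pm$ on the two sheets. It follows that
$$\int\phi(x)Y_j\,d\mu_j\to\int\phi\,(Y_++Y_-)\,dx\qquad(\phi\in C_c(\mathbb R^2)). \tag{3.4}$$

Since $\Delta z=e^{2\omega}H\nu_3$, the functions $z/\varepsilon$ are bounded in $W^{2,2}_{\rm loc}$ on each sheet. Let $z_\pm$ and $H_\pm$ be the limits of $z/\varepsilon$ and $H/\varepsilon$. Then $z_\pm$, $\nabla z_\pm$ and $H_\pm$ have $L^2(\mathbb R^2)$ norm at most $K$, and $\Delta z_\pm=\pm H_\pm$ away from $p$.

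A point has zero capacity, so this equation holds across $p$ and $z_\pm\in W^{2,2}(\mathbb R^2)$. By (3.4),
$$w=z_+-z_-,\qquad\Delta w=H_++H_- .$$

*The value at $p$.* Cauchy–Schwarz gives $|\langle z\rangle'(s)-\langle z\rangle'(0)|\le CK\varepsilon\varrho(s)$. Hence, for fixed $k$,
$$\langle z\rangle(L_+-k)-\langle z\rangle(-L_-+k)=(L_++L_--2k)\langle z\rangle'(0)+O(K\varepsilon e^{-k/2}).$$
Divided by $\varepsilon$, the left side tends to the mean of $w$ over $|x-p|=e^{-k}$. Letting $k\to\infty$ gives
$$w(p)=\lim 2L\langle z\rangle'(0)/\varepsilon .$$

By Lemma 2.2(a), $\langle f\rangle'(0)/\lambda-n(a(0))\to0$. Along any subsequence with $\lambda\le\varepsilon^2$, both $L\langle z\rangle'(0)/\varepsilon$ and $L\lambda/\varepsilon$ therefore tend to zero.

If instead $\lambda>\varepsilon^2$, then $\varepsilon L_+\to0$. Lemma 2.1(b) and (3.3) then give $n(a(0))\to e_3$, so $\langle z\rangle'(0)/\lambda\to1$. In both cases (3.2) follows. ∎

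## 4. The neck cannot push the sheets apart

For fixed $k\ge0$, define the flux
$$X_k=\langle H\rangle'(L_+-k)-\langle H\rangle'(-L_-+k).$$

We call a neck **symmetric** if it is invariant under the half-turn $(x,z)\mapsto(-x,z)$, with each end preserved. The half-turn then acts on $\mathcal C$ by $\theta\mapsto\theta+\pi$. In particular, $p=0$.

**Lemma 4.1.**

(a) Consider positive necks with $\|H_j\|_2+\|W_j\|_2\le\varepsilon_j\to0$ and $\lambda_j\to0$. Then $\limsup_jX_k/\varepsilon_j\le Ce^{-k/2}$. For symmetric necks the same bound holds for $|X_k|$.

(b) There is $\varepsilon_1>0$ with the following property. If positive necks satisfy $\|H_j\|_2+\|W_j\|_2\le\varepsilon_1$ and $\lambda_j\to0$, then $(f_j-P_j)/\lambda_j\to f_c$ in $C^2_{\rm loc}$ after normalisation.

*Proof.* In Steps 1–3 we assume only that $\|H\|_2+\|W\|_2\le\varepsilon$, with $\varepsilon$ and $\lambda$ below a universal constant.

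**Step 1: regularity.** Put $h=\lambda H$ and $\ell=\varrho/\lambda$. On $\mathcal C$,
$$\Delta h+Vh=\gamma:=\lambda e^{2\omega}W,\qquad \|\gamma\|_{L^2(I_s)}\le C\varepsilon\lambda\varrho(s),\qquad\|h\|_{L^2(I_s)}\le \frac{C\varepsilon}{\ell(s)}. \tag{4.1}$$

Work on any fixed enlargement of $[-L_-,L_+]$. There (C) and Lemma 2.2(c,d) give $|A|\le C/\varrho$. Hence $V$ and $\Delta\omega$ are bounded, and
$$\|h\|_{W^{2,2}(I_s)}\le C\big(\|h\|_{L^2(I_{s-1}\cup I_{s+1})}+\varepsilon\lambda\varrho(s)\big). \tag{4.2}$$
Also $\omega-\log\varrho(s)$ and $\nu$ are bounded in $C^1(I_s)$. The equation $\Delta f=e^{2\omega}H\nu$ then bounds $(f-P)/\varrho(s)$ in $C^{2,1/2}(I_s)$.

So the convergence in Lemma 2.2 holds in $C^2_{\rm loc}$ on this range. In particular, $V-V_c\to0$ uniformly there as $\varepsilon\to0$.

**Step 2: decay of $h$.** Let $\eta>0$ be a small constant, fixed below. Choose $s_0$ so that $V\le\eta$ for $|s|\ge s_0$ in this range, once $\varepsilon$ is small. Put
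$$\tau=\max_{|s|\le s_0}|h|,\qquad\sigma=\varepsilon\lambda^{3/4},\qquad u=\tau\ell^{1/4}+\sigma\ell^{3/4},\qquad\kappa=u/\ell .$$
We claim that, on this range,
$$\|h\|_{W^{2,2}(I_s)}\le C\kappa(s). \tag{4.3}$$

We treat $s\ge0$; the other side is the same. We have $\kappa(L_+)\ge\varepsilon\lambda$. By Lemma 2.1(c), for $0\le s\le s'$,
$$C^{-1}e^{-4(s'-s)/5}\le\kappa(s')/\kappa(s)\le Ce^{-(s'-s)/5}.$$
Let $N=\max_{[s_0,L_+]}\|h(s,\cdot)\|_{L^2(S^1)}/\kappa(s)$.

By (4.2), $\langle h\rangle$ and $\langle h\rangle'$ are $O(\varepsilon\lambda)$ at $L_+$. Integrating (4.1) twice from $L_+$ gives
$$|\langle h\rangle(s)|\le C\varepsilon\lambda(1+L_+-s)+C\eta N\int_s^{L_+}(s'-s)\kappa(s')\,ds'\le C(1+\eta N)\kappa(s).$$
For each nonzero Fourier mode, the Dirichlet Green function on $[s_0,L_+]$ is bounded by $e^{-|s-s'|}$. Hence
$$\|(h-\langle h\rangle)(s,\cdot)\|_{L^2(S^1)}\le C\tau e^{s_0-s}+C\varepsilon\lambda+\eta N\int_{s_0}^{L_+}e^{-|s-s'|}\kappa(s')\,ds' .$$

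Together these give $N\le C(s_0)+C\eta N$, where the last $C$ is universal. Fix $\eta$ with $C\eta\le\frac12$. Then $N\le C$, and (4.2) gives (4.3). Note also that $\tau\le C\varepsilon$, by (4.1) and (4.2).

**Step 3: distance from the catenoid.** Normalise, and write $\psi/\sqrt\lambda=\psi_c+\chi$.

By (4.3), $\|U\|_{L^2(I_s)}\le Cu(s)$ on $[-L_-,L_+]$. Outside this interval the same bound is trivial, since $u\ge c\varepsilon$ there. So we may apply (2.3) to $\psi/\sqrt\lambda$, with $s_*=0$ and
$$d=Cu\ell^{1/2}=C(\tau\ell^{3/4}+\sigma\ell^{5/4}).$$
Both exponents lie strictly between $\frac12$ and $\frac32$. Both sums in (2.3) are therefore $O(d(s))$. Using Lemma 2.1(d), and then Schauder estimates for $D\chi=UJ\psi/\sqrt\lambda$, we get
$$\|\chi\|_{C^{1,1/2}(I_s)}\le Cu\ell^{1/2}\qquad(-L_-\le s\le L_+). \tag{4.4}$$

Where $u$ is small, (2.2) and (4.4) give $|\sqrt V-\sqrt{V_c}|\le Cu$. Elsewhere this holds because $V$ is bounded. Thus $|V-V_c|\le Cu(e^{-|s|}+u)$. Since $|h|\le Cu/\ell$ and $\sigma^3\ell^{5/4}=\varepsilon^3\lambda\varrho^{5/4}$, we obtain
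$$|(V-V_c)h|\le C(\tau+\sigma)^2e^{-|s|/5}+C\varepsilon^3\lambda\varrho^{5/4}. \tag{4.5}$$

**Step 4: the quadratic term has a sign.** Now take a sequence as in (a). The function $Z=1-s\tanh s$ solves $Z''+V_cZ=0$. Set
$$Q=\int_{-L_-+k}^{L_+-k}Z\,\langle(V_c-V)h\rangle\,ds .$$
After passing to a subsequence, $\tau/\sigma$ is either bounded or tends to infinity. If it is bounded, (4.5) gives $Q=o(\varepsilon\lambda L)$. If it tends to infinity, we claim that
$$Q=\big(\tfrac12+o(1)\big)\tau^2+o(\varepsilon\lambda L). \tag{4.6}$$

By (4.3), $h/\tau$ subconverges locally uniformly to a solution $\dot h$ of $\Delta\dot h+V_c\dot h=0$. It satisfies $|\dot h|\le Ce^{-3|s|/4}$ and $\max_{|s|\le s_0}|\dot h|=1$.

The radial solutions are spanned by $\tanh s$ and $Z$, and none of them decays. Modes of order at least two vanish by the maximum principle, since $V_c\le2$. After shifting $\theta$ and normalising again, we therefore have
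$$\dot h=\cos\theta/\cosh s .$$
In particular, this case cannot occur for symmetric necks.

By (4.4), $\chi/\tau$ subconverges in $C^1_{\rm loc}$ to some $\dot\chi=O(e^{3|s|/4})$. It solves $D\dot\chi=\frac12\cos\theta\,J\psi_c$. Hence, for some $\alpha,\beta\in\mathbb C^2$,
$$\dot\chi=\tfrac18\Big(e^{-s/2+3i\theta/2}-2se^{-\zeta/2},\ \ e^{s/2-3i\theta/2}+2se^{\zeta/2}\Big)+\alpha e^{\zeta/2}+\beta e^{-\zeta/2}.$$
Three conditions at $s=0$ determine the constants:

- $a(0)=(\sqrt\lambda,0)$ gives $\alpha=0$.
- $|b(0)|^2=\lambda$ gives $\operatorname{Re}\beta_2=0$.
- $\langle\operatorname{Im}\Phi(\psi)\rangle=0$ says that $(\beta_1,-i\beta_1,\beta_2)$ is real.

Thus $\beta=0$.

By direct computation, the variations of $|\psi|^2$ and $q$ at $\psi_c$ in the direction $\dot\chi$ are $\frac12\cos\theta$ and $\frac i2\sinh s\sin\theta$. Since $q_c=-1$, the modulus $|q|$ does not change to first order. So (2.2) gives
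$$(V-V_c)/\tau\to-\tfrac12V_c\dot h\quad\text{locally uniformly}.$$
Finally,
$$\int_{\mathbb R}Z\,\big\langle\tfrac12V_c\dot h^2\big\rangle\,ds=\tfrac12\int_{\mathbb R}(1-s\tanh s)\operatorname{sech}^4s\,ds=\tfrac12\big(\tfrac43-\tfrac13\big)=\tfrac12 .$$
Estimate (4.5) controls the tails of the integral $Q$. This proves (4.6).

**Step 5: conclusion.** Average (4.1), multiply by $Z$, and integrate:
$$\Big[Z\langle h\rangle'-Z'\langle h\rangle\Big]_{-L_-+k}^{L_+-k}=Q+\int_{-L_-+k}^{L_+-k} Z\langle\gamma\rangle\,ds .$$
At both endpoints, $Z=-(1+o(1))L$ and $Z'=O(1)$. Also $\langle h\rangle$ and $\langle h\rangle'$ are $O_k(\varepsilon\lambda)$ there. Therefore
$$-\frac{X_k}{\varepsilon}=\frac{Q}{\varepsilon\lambda L}+O(e^{-k/2})+o(1). \tag{4.7}$$
Together with Step 4, this proves (a).

With $k=0$, (4.7) gives $Q=O(\varepsilon\lambda L)$. In both cases of Step 4 it follows that $\tau\le\lambda^{1/3}$ for large $j$. Since the sequence was arbitrary, this inequality holds whenever $\varepsilon$ and $\lambda$ are below a universal constant. Under the hypotheses of (b) we thus have $\tau,\sigma\to0$. Then (4.4) gives $\chi\to0$ in $C^1_{\rm loc}$, which proves (b). ∎

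**Proposition 4.2.** In Proposition 3.1, assume also that $\|W_j\|_2=O(\varepsilon_j)$. Then, along a subsequence, there is $m\ge0$ such that
$$\frac1{\varepsilon_j}\int W_j\,\phi(x)\,d\mu_j\to\int\Delta w\,\Delta\phi\,dx+m\,\phi(p)\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^2).$$
For symmetric necks, $m=0$.

*Proof.* Let $W_\pm\in L^2(\mathbb R^2)$ be the weak limits of $W_j/\varepsilon_j$ on the two sheets. By Step 1 above, $V\to0$ locally uniformly on the sheets, and $H_j/\varepsilon_j\rightharpoonup H_\pm$ in $W^{2,2}_{\rm loc}$. Hence $\Delta H_\pm=W_\pm$ away from $p$.

A distribution in $W^{-2,2}(\mathbb R^2)$ supported at $p$ is a multiple of $\delta_p$. Thus
$$W_++W_-=\Delta^2w+m\delta_p$$
for some $m\in\mathbb R$. The flux of $\nabla(H_++H_-)=\nabla\Delta w$ through small circles about $p$ tends to $-m$. In other words,
$$-m=2\pi\lim_{k\to\infty}\lim_{j\to\infty}X_k/\varepsilon_j .$$
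Apply Lemma 4.1(a), with $\varepsilon_j$ replaced by a fixed multiple, and then (3.4). ∎

## 5. Finite-time pinching

### The initial data

Fix a smooth nonincreasing cutoff $\xi$ that equals $1$ on $[0,\frac12]$, is positive on $[0,1)$, and vanishes on $[1,\infty)$. Write $r=|x|$. We use two initial gaps:
$$\text{Case I: }\ w_0=\xi(r/R)(1+r^4+r^6),\qquad\text{Case II: }\ w_0=\xi(r/R)(-9r^2+r^4+r^6).$$
Let $\hat w$ be the $L^2$ solution of $\hat w_t+\Delta^2\hat w=0$ with $\hat w(0)=w_0$.

The polynomial
$$1-64t-576\,t\,r^2+r^4+r^6$$
solves this equation, and equals $-9r^2+r^4+r^6$ at $t=1/64$. The biharmonic heat kernel is a Schwartz function. So, as $R\to\infty$, $\hat w$ converges smoothly on $\{r\le1\}\times[0,1]$ to this polynomial in Case I, and to its time translate in Case II.

At $t=1/64$ the polynomial has radial derivative at most $-8r$ on $[0,1]$. We may therefore fix $R\ge2$ so large that, for some $t_*\in[0,\frac12)$,
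$$\hat w_t<0\ \text{ on }\{r\le1\}\times[0,1],\qquad\hat w(0,t_*)=0,\qquad\hat w(x,t_*)<0\ \text{ for }0<r\le1. \tag{5.1}$$
Here $t_*$ is close to $1/64$ in Case I, and $t_*=0$ in Case II.

Let $\varepsilon>0$ be small. In Case I let $\lambda_0$ be the small solution of $2\lambda_0\log(1/\lambda_0)=\varepsilon$. In Case II let $\lambda_0=\varepsilon^2$. Let $f^\varepsilon$ be the union of the graphs $z=\pm z^\varepsilon(r)$ over $r\ge\lambda_0$, where
$$z^\varepsilon=\xi(r)\,\lambda_0\operatorname{arcosh}\frac r{\lambda_0}+\frac\varepsilon2\Big(1-\xi\big(r/\sqrt{\lambda_0}\big)\Big)\big(w_0-\xi(r)w_0(0)\big).$$
Orient the sheet $z=+z^\varepsilon$ upwards, and call it the upper sheet.

This is a smooth neck. It is a catenoid for $r\le\sqrt{\lambda_0}/2$ and is flat for $r\ge R$. The second summand has first derivative $O(\varepsilon r)$ and second derivative $O(\varepsilon)$. It follows that
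$$|H|+|z|\le C\varepsilon,\qquad G[f^\varepsilon]/\varepsilon\to w_0 .$$
The neck is positive, because $\psi=\sqrt{\lambda_0}\,\psi_c$ near its waist. In Case I we have $z^\varepsilon>0$ for $\lambda_0<r<R$.

A **base surface** $M$ is a closed immersed surface, possibly disconnected, whose part over $B_{10}(0)$ consists of two copies of the disc $B_{10}(0)\cap\{z=0\}$. In Case I we also require invariance under the half-turn, with each of these discs preserved.

Let $F^\varepsilon$ be obtained by replacing the two discs with the corresponding part of the dilated neck $\varepsilon f^\varepsilon$. Then $\mathcal W(F^\varepsilon)=\mathcal W(M)+O(\varepsilon^2)$.

**Proposition 5.1.** For every sufficiently small $\varepsilon$, all immersions in some $C^\infty$-neighbourhood of $F^\varepsilon$ pinch at a time $T<\varepsilon^4$.

*Proof.* Throughout, $F(t)$ is a flow whose initial value is as close to $F^\varepsilon$ as needed, depending on $\varepsilon$. Constants are independent of $\varepsilon$.

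**Step 1: localisation.** Fix $r_1<1/10$ such that $M$ has curvature at most $\eta_0/8$ in every ball of radius $3r_1$. Consider the condition

**(O)** $F(t)$ has curvature at most $\eta_0$ in $B_{r_1}(y)$ for all $|y|\ge1$.

Suppose (O) holds up to a time $t\le\varepsilon^4$. Then (B) bounds $A,\dots,\nabla^6A$, and hence the velocity, wherever $|F|\ge1$. Integrating in time gives
$$F(t)-F^\varepsilon=O(\varepsilon^4)\quad\text{in }C^4\text{ on }\{|F^\varepsilon|\ge3/2\}. \tag{5.2}$$
All other points remain in $B_{8/5}(0)$.

On $\{|F^\varepsilon|<10\}$ put $\tilde F=F^\varepsilon+\xi(|F^\varepsilon|/8)(F-F^\varepsilon)$, and extend it by two flat ends. Then
$$f(t)=\varepsilon^{-1}\tilde F(\varepsilon^4t)$$
is a smooth family of necks with fixed ends. From now on $t$ denotes the rescaled time. The normal velocity $v$ of $f$ equals $-W$ over $\{|x|\le1/\varepsilon\}$.

Integrate (1.1) over the fixed annulus $\{|F^\varepsilon|\le3\}$. The boundary terms are bounded and act for an unscaled time at most $\varepsilon^4$. By (5.2) and the velocity bound, the rest of $\tilde F$ contributes $O(\varepsilon^4)$ to the scale-invariant quantities below. Thus $f$ satisfies
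$$\|H(t)\|_2^2+\int_0^t\big(\|W\|_2^2+\|v\|_2^2\big)\,dt'\le C\varepsilon^2. \tag{5.3}$$
By (3.1),
$$\frac d{dt}\|z\|_2^2=\int(2z\nu_3-z^2H)\,v\,d\mu\le C\|z\|_2\|v\|_2 .$$
Hence $\|z(t)\|_2\le C\varepsilon$. By $(*)$, every $f(t)$ is positive. By Proposition 3.1, $\lambda(t)\le C\varepsilon$.

Let $T'\in(0,1]$ be the supremum of the rescaled times up to which the flow exists, (O) holds, and $|p|\le2$ for every choice of centre.

**Step 2: a pinching criterion.** *Suppose $T'<1$ and $|p|\le3/2$ on some interval $[t',T')$. Then the flow pinches at time $\varepsilon^4T'$, and $\lambda(t)\to0$ as $t\to T'$.*

Before $T'$, condition (O) always holds in the stronger form with radius $2r_1$ and bound $\eta_0/2$. For $|y|\ge2$ this follows from (5.2). For $1\le|y|\le2$ it follows from the first part of Lemma 2.2(d), since $P$ is bounded.

If the flow were smooth at $T'$, then (O) would persist slightly longer. By $(*)$, so would $|p|\le2$. This contradicts the definition of $T'$. Hence $\varepsilon^4T'$ is the maximal existence time.

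By (O) and Lemma 2.2(d), the unscaled surface has curvature at most $\eta_0$ in all balls of radius $c\varepsilon\lambda(t)$. Thus (A) gives $\lambda(t)^4\le C(T'-t)$. By Lemma 2.2(a), the curvature of $f(t)$ near the centre is somewhere at least $c/\lambda(t)$, which tends to infinity.

By (5.3), there are $t_k\to T'$ with $(T'-t_k)\|W(t_k)\|_2^2\to0$. Hence $\lambda(t_k)^2\|W(t_k)\|_2\to0$. Dilate $f(t_k)$ by the factor $\max\{1,(\|W(t_k)\|_2/\varepsilon)^{1/2}\}$. The resulting necks have $\|H\|_2+\|W\|_2\le C\varepsilon$, and their sizes still tend to zero. Lemma 4.1(b) gives convergence to the catenoid.

**Step 3: the limit equation.** Take $\varepsilon_j\to0$ and such flows, with stopping times $T_j'\to T_\infty$. Put $w_j(t)=G[f_j(t)]/\varepsilon_j$. Since $\operatorname{div}(z\phi(x)e_3)=\phi$,
$$\frac d{dt}w_j(t)(\phi)=\frac1{\varepsilon_j}\int v_j\,\phi\,d\mu_j. \tag{5.4}$$

By (E) and (3.1), the areas over bounded sets of $x$ are uniformly bounded. So, by (5.3), the $w_j$ are equicontinuous in time as distributions. Pass to a subsequence such that $w_j(t_j)\to w(t)$ whenever $t_j<T_j'$ and $t_j\to t$.

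Proposition 3.1 bounds $w(t)$ in $W^{2,2}(\mathbb R^2)$, uniformly in $t$. By (3.4), $\int\phi^2d\mu_j\to2\int\phi^2dx$ at each time. Then (5.3) and (5.4) give $w_t\in L^2(\mathbb R^2\times(0,T_\infty))$. By interpolation, $w$ is continuous on $\mathbb R^2\times[0,T_\infty]$.

Let $\mathcal P$ be the set of all limit points of sequences $(p_j(t_j),t_j)$ with $t_j<T_j'$. It contains a point at every time in $[0,T_\infty]$. By (3.2),
$$w\ge0\quad\text{on }\mathcal P. \tag{5.5}$$

Let $0\le t'<t''\le T_\infty$. Let $\phi\in C_c^\infty(\mathbb R^2\times[t',t''])$ be nonnegative on $\mathcal P\cap\{t'<t<t''\}$. We claim that
$$\int_{t'}^{t''}\!\!\int\big(w_t\phi+\Delta w\,\Delta\phi\big)\,dx\,dt\le0. \tag{5.6}$$
To see this, put
$$E_j(t)=\frac1{\varepsilon_j}\int W_j\phi\,d\mu_j-\int\Delta w\,\Delta\phi\,dx,\qquad K_j(t)=\frac{\|W_j\|_2}{\varepsilon_j},$$
with both set to zero for $t\ge T_j'$. Then $|E_j|\le C(1+K_j)$.

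Fix $\eta>0$ and $t\in(t',t'')$. Along subsequences on which $K_j(t)$ is bounded, Proposition 4.2 gives $\liminf E_j(t)\ge0$. Along those on which $K_j(t)\to\infty$, the term $\eta K_j^2$ dominates $|E_j|$. Hence
$$\liminf_j\,(E_j+\eta K_j^2)(t)\ge0 .$$
These functions are uniformly bounded below. Fatou's lemma and (5.3) give $\liminf\int E_j\,dt\ge-C\eta$. By (5.4), $\int E_j\,dt$ converges to minus the left side of (5.6). Letting $\eta\to0$ proves the claim.

For symmetric flows $m=0$ in Proposition 4.2. The same argument then gives equality in (5.6) for every $\phi$.

**Step 4: the symmetric flows in Case I.** Take the initial data $F^{\varepsilon_j}$ themselves. By uniqueness the flows stay symmetric, so $p_j=0$. By Step 3, $w$ solves the biharmonic heat equation. Hence $w=\hat w$.

Now (5.5) and (5.1) give $T_\infty\le t_*$. Thus Step 2 applies for large $j$, and $\lambda_j(t)\to0$ as $t\to T_j'$. Apply (3.2) at times tending to $T_\infty$ at which $\lambda_j\le\varepsilon_j^2$. This gives $\hat w(0,T_\infty)=0$. Therefore $T_j'\to t_*$.

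**Step 5: arbitrary perturbations.** Suppose the proposition fails for a sequence $\varepsilon_j\to0$. For each $j$ there are then initial data, arbitrarily close to $F^{\varepsilon_j}$, that do not pinch before time $\varepsilon_j^4$. We can choose them, together with times $t_j<T_j'$, so that
$$t_j\to t_*,\qquad|p_j(t_j)|\le\tfrac12,\qquad w_j(t_j)\to\hat w(t_*).$$
In Case II take $t_j=0$. In Case I take $t_j$ just below the singular time found in Step 4, and use continuous dependence on $[0,t_j]$.

Form the limit $w$ of Step 3 for these flows. Then $T_\infty\ge t_*$ and $w(t_*)=\hat w(t_*)$. By (5.1) and continuity, there is $t^+\in(t_*,1)$ such that
$$w<0\quad\text{on }\{|x|=1\}\times[t_*,\min(t^+,T_\infty)].$$
By (5.5), $\mathcal P$ avoids this set. By $(*)$, the jumps of $p_j$ are $O(\varepsilon_j)$. So, for large $j$, the neck cannot cross the unit circle:
$$|p_j|<1\quad\text{on }[t_j,\min(t^+,T_j')). \tag{5.7}$$

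Suppose that $T_\infty>t_*$, and fix $t''\in(t_*,\min(t^+,T_\infty))$. On $\mathcal P\cap\{t_*<t\le t''\}$ we have
$$w\ge0>\hat w, \tag{5.8}$$
by (5.5), (5.7) and (5.1).

We may therefore take $\phi=w-\hat w$ in (5.6) on $[t_*,t'']$. Indeed, approximate it by smooth compactly supported functions, both in $L^2_tW^{2,2}_x$ and locally uniformly. Then add a vanishing multiple of a bump function equal to one on the unit disc. The result is
$$\tfrac12\|(w-\hat w)(t'')\|_{L^2}^2+\int_{t_*}^{t''}\|\Delta(w-\hat w)\|_{L^2}^2\,dt\le0 .$$
Hence $w(t'')=\hat w(t'')$. This contradicts (5.8), since $\mathcal P$ contains a point at time $t''$.

So $T_j'\to t_*$. By (5.7) and Step 2, these flows pinch before time $\varepsilon_j^4$ for large $j$. This contradicts their choice. ∎

## 6. Proofs of the theorems

Any surface can be flattened near a point with an arbitrarily small change in $C^1$ and in energy. Write it as the graph of a function $O(|x|^2)$ over its tangent plane, and multiply that function by $1-\xi(|x|/\rho)$. The energy changes by $O(\rho^2)$.

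**Proof of Theorem 1.** Let $S$ be an embedded sphere of revolution, flat near both poles, with $\mathcal W(S)<4\pi+\delta/4$. Take two coincident copies of $S$, labelled outer and inner.

In the southern flat disc, insert $g$ small disjoint copies of a Case I neck $f^{\varepsilon'}$, in a pattern invariant under the half-turn. Place each so that its upper sheet lies outside $S$ and joins the outer copy. Fix $\varepsilon'$ so small that the resulting surface $M$ has $\mathcal W(M)<8\pi+\delta$.

After a translation and dilation, $M$ is a Case I base surface with its north pole at the origin. Form $F^\varepsilon$, again joining the upper sheet to the outer copy. This surface consists of two spheres joined by $g+1$ necks. It is orientable of genus $g$, and has energy below $8\pi+\delta$ for small $\varepsilon$.

Since $z^\varepsilon,z^{\varepsilon'}\ge0$, the two copies touch but do not cross. Near each waist they are strictly separated, apart from the waist circle itself. Pushing the outer copy slightly outwards, away from the waists, gives embeddings that converge smoothly to $F^\varepsilon$.

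So the neighbourhood in Proposition 5.1 contains a nonempty open set of embeddings with the required energy bound. For $g\le1$ the whole construction can be made rotationally symmetric. ∎

**Proof of Theorem 2.** After a small perturbation, some point of the image of $F_0$ has exactly one preimage. Flatten $F_0$ there. Place a tiny copy of $S$ on the flat part, touching it along a polar disc.

After a rigid motion and a dilation, the disjoint union is a Case II base surface. Its energy is less than $\mathcal W(F_0)+4\pi+\delta$. Apply Proposition 5.1 with $\varepsilon$ small, and undo the rigid motion and dilation.

The resulting immersion is defined on $\Sigma\#S^2=\Sigma$. It differs from the flattened $F_0$ only on a small disc whose image is small, so it is $C^0$-close to $F_0$. It is regularly homotopic to $F_0$ by the Smale–Hirsch theorem [Hi], because the obstruction for a disc relative to its boundary lies in $\pi_2(SO(3))=0$. All these properties are open. ∎

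**Proof of Theorem 3.** Choose two discs of revolution $z=\pm\varphi(r)$, $r\le\alpha$, with the prescribed boundary data. Take $\varphi\ge0$, vanishing exactly on a small interval $[0,\rho]$. Make both discs spherical near the boundary, so that all compatibility conditions hold. For $\alpha=1$, take two tangent unit hemispheres flattened near the origin; their total energy is as close to $4\pi$ as we wish.

Dilate so that the part over $B_{10}(0)$ is flat, and insert the Case I neck to obtain $F^\varepsilon$. Separate the sheets by an arbitrarily small rotationally symmetric perturbation, supported away from the boundary. This gives an embedded annulus.

Its clamped flow remains rotationally symmetric [Sc]. The energy decreases, so $\int|A|^2d\mu$ is bounded uniformly in $t$ and $\varepsilon$ by Gauss–Bonnet. By rotational symmetry, a small ball of radius $r_1$ centred at distance at least $1$ from the axis carries curvature at most $Cr_1$.

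Thus (B) applies to such balls away from the boundary, without assuming (O). It gives (5.2) on $\{3/2\le|F^\varepsilon|\le9\}$. This is all that was needed to construct the necks $f(t)$, to prove (5.3), and to carry out Step 3 of Proposition 5.1.

Suppose these flows existed up to time $\varepsilon_j^4$ for a sequence $\varepsilon_j\to0$. The necks are symmetric, so Step 3 would give $w=\hat w$ on $[0,1]$. Then (5.5) would give $\hat w(0,1)\ge0$, contradicting (5.1). Hence the maximal existence time is finite for small $\varepsilon$. Undoing the dilation completes the proof. ∎
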